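\documentclass[a4paper,11pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm,enumerate}
\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}
\usepackage[text={6.3in,8.6in},centering]{geometry}

\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{pro}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{den}[thm]{Definition}
\newtheorem{oss}[thm]{Remark}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb{R}}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\tr}{tr}

\begin{document}

\title[A nonlinear characterization of compactness]{A nonlinear characterization of compactness:\\ nonuniqueness for the mean curvature flow of entire graphs}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that on every noncompact Riemannian manifold of dimension $N\ge2$, stochastically complete or not, some smooth bounded initial datum gives rise to infinitely many smooth bounded solutions of the mean curvature flow of graphs. In $\R^N$ this answers in the negative the uniqueness question left open by the existence theorem of Ecker and Huisken. We also find the optimal power growth for uniqueness in $\R^N$: the condition $|\nabla u_0|=O(|x|^m)$ guarantees uniqueness if and only if $m\le2$.

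\vskip8pt
\noindent\textsc{Résumé}. Sur toute variété riemannienne non compacte de dimension $N\ge2$, stochastiquement complète ou non, il existe une donnée initiale lisse et bornée pour laquelle le flot de courbure moyenne des graphes possède une infinité de solutions lisses et bornées. Dans $\R^N$, cela répond par la négative à la question d'unicité laissée ouverte par le théorème d'Ecker et Huisken. De plus, la condition $|\nabla u_0|=O(|x|^m)$ y assure l'unicité si et seulement si $m\le2$.
\end{abstract}

\maketitle

\section{Introduction}

Let $M$ be a connected Riemannian manifold without boundary, of dimension $N\ge2$ and not necessarily complete. A bounded solution of a diffusion equation on $M$ is not determined by its initial datum if something can come in from infinity in finite time. For the heat equation this happens exactly when $M$ is \emph{stochastically incomplete}, that is, when Brownian motion explodes with positive probability \cite[Theorem 8.18]{Gr}.

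Grillo, Ishige and Muratori \cite{GIM} discovered that the same linear property decides uniqueness of bounded nonnegative solutions to $u_t=\Delta\phi(u)$ when $\phi$ is concave. Their theorem was extended in \cite{GIMP} to all continuous, nondecreasing, nonconstant $\phi$, and there are counterparts for weighted graphs \cite{BHSW} and for nonlocal operators \cite{CH}. For the fast diffusion equation even boundedness can be dropped. Herrero and Pierre \cite{HP} proved existence, and uniqueness of strong solutions, in $\R^N$ with no condition at infinity; see \cite{GMP} for manifolds.

It is natural to ask whether these two principles hold for the basic nonlinear diffusion of geometry, the \emph{mean curvature flow} of graphs in $M\times\R$:
\begin{equation}\label{mcf}
\begin{cases}
u_t=\sqrt{1+|\nabla u|^2}\,\operatorname{div}\Big(\dfrac{\nabla u}{\sqrt{1+|\nabla u|^2}}\Big) & \text{in } M\times(0,T)\,,\\
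u(\cdot,0)=u_0 & \text{in } M\,.
\end{cases}
\end{equation}
The analogy with fast diffusion is close. On the real line the slope $w=u_x$ solves $w_t=(\arctan w)_{xx}$, and $\arctan$ is one of the nonlinearities admitted in \cite{GIM}. Moreover, Ecker and Huisken \cite{EH} proved in 1991 that in $\R^N$ every locally Lipschitz $u_0$ gives rise to a global solution, whatever its behaviour at infinity.

Whether that solution is \emph{unique} is a well-known problem, for which we refer to the introductions of \cite{BCaL,DS}. The answer is positive in dimension one \cite{CK,BBL2,DS}, for radial data \cite{BChL,DS}, for data that are convex \cite{BBL1} or convex at infinity \cite{BCaL}, and for proper graphs under a lower bound on the second fundamental form \cite{DS}. Without structural assumptions, the best result we know of is due to Barles, Biton, Bourgoing and Ley \cite{BBBL}. It gives uniqueness when
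\begin{equation}\label{growth}
|\nabla u_0(x)|\le C\,(1+|x|^m)\qquad\text{a.e.\ in }\R^N
\end{equation}
with $m<(1+\sqrt5)/2$. To our knowledge the general problem has remained open, even for smooth bounded data.

We shall show that both principles fail for \eqref{mcf}. Uniqueness of bounded solutions characterizes \emph{compactness} instead of stochastic completeness. In $\R^N$ a condition at infinity on the datum is needed, and we determine the critical power in \eqref{growth}.

\subsection{Statement of the main results}
Solutions are always classical, see Section \ref{prelim}.

\begin{thm}\label{main}
Let $M$ be a connected Riemannian manifold without boundary, of dimension $N\ge2$, and let $T\in(0,+\infty]$. The following are equivalent:
\begin{enumerate}[(a)]
\item $M$ is noncompact.
\item There are a datum $u_0\in C^\infty(M)$ and a point $(o,t_0)\in M\times(0,T)$ such that, for every $c\in[-1,1]$, problem \eqref{mcf} has a solution $u\in C^\infty(M\times[0,+\infty))$ with $|u|\le5$ and $u(o,t_0)=c$.
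\item For some smooth bounded datum, problem \eqref{mcf} has two different bounded solutions.
\end{enumerate}
\end{thm}

\begin{thm}\label{sharp}
Let $M=\R^N$ with $N\ge2$, let $T\in(0,+\infty]$ and $m\ge0$. The following are equivalent:
\begin{enumerate}
\item[(a')] $m\le2$.
\item[(b')] For every locally Lipschitz $u_0$ that satisfies \eqref{growth} for some $C$, problem \eqref{mcf} has exactly one solution.
\end{enumerate}
\end{thm}

No growth condition is imposed on the solutions in (b'). Together with the one-dimensional results quoted above, Theorem \ref{main} settles the Euclidean problem in every dimension.

\begin{cor}
Every smooth entire graph over $\R^N$ has a unique evolution by mean curvature through entire graphs if and only if $N=1$.
\end{cor}

\begin{oss}
In $\R^2$ the datum of Theorem \ref{main} is explicit, and its support has finite area: see \eqref{explicit}. On every manifold the datum we construct does not depend on $T$, and $t_0$ can be taken arbitrarily small.
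\end{oss}

\begin{oss}
Several ingredients have antecedents. Thin cusps appear in Ilmanen's study \cite{I} of the generalized flow of noncompact sets. Peachey \cite{P} obtained nonuniqueness for curve shortening flow by a suitable choice of the ambient surface. Thin grim reapers were used as barriers by Colding and Minicozzi \cite{CM}, and the barrier behind Proposition \ref{erosion} imitates the ancient pancakes of \cite{BLT}. The uniqueness proof doubles the variables as in \cite{BBBL}, but with a penalization given by the grim reaper profile. The main new point is the competition between two fronts described in the next section.
\end{oss}

Section \ref{plane} describes the mechanism in the plane. Section \ref{prelim} contains the basic facts on solutions and the statements of two comparison results. Theorems \ref{main} and \ref{sharp} are proved in Section \ref{proofs}. The comparison results are proved in Appendix \ref{barriers}, and Appendix \ref{channels} shows that every noncompact manifold has room for our construction.

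\section{The planar case}\label{plane}

This section is only meant as a guide, and its informal arguments are not used in the proofs. Fix once and for all a smooth odd function $\vartheta:\R\to[-1,1]$ which vanishes near $0$ and equals $1$ on $[1,+\infty)$. For large $x$, the datum in $\R^2$ is
\begin{equation}\label{explicit}
u_0(x,y)=5\,\vartheta\big(-2e^{x/4}\sin(e^xy)\big)\quad\text{if } |y|\le2\pi e^{-x},\qquad u_0(x,y)=0\quad\text{otherwise},
\end{equation}
and it is cut off smoothly on the left. Crossing the cusp one meets a trench, a wall, a second trench and a second wall, all of width close to $\pi e^{-x}$.

The grim reaper $z=k^{-1}\log\cos(ky)-kt$ shows that the free edge of a wall of width $\pi/k$ recedes with speed $k$. By rotation invariance, this is so in every direction of the $(x,z)$-plane. For the same reason, a trench of that width closes with speed $k$, starting from any place where its two sides are joined. Here $k=e^x$, so both fronts can come from infinity and reach the abscissa $x$ at time $e^{-x}$. At heights $0<z<2$, the erosion that starts from the top of the walls does not arrive earlier.

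Thus at time $e^{-x}$ the two walls either disappear or merge, and to leading order the race is a tie. If merging is slightly ahead, it leaves behind a single wall which is three times as thick. Such a wall recedes three times more slowly, so the lead grows. We shall prove that this feedback prevails over all lower order errors, at the price of a summable loss of height. Hence, by filling the trenches arbitrarily far away, one forces $u>1$ at a fixed point of the axis $y=0$ and at a fixed time. By digging out the walls arbitrarily far away, one forces $u<-1$ there.

\section{On solutions and channels}\label{prelim}

\begin{den}
A \emph{solution} to \eqref{mcf} is a function $u\in C(M\times[0,T))\cap C^\infty(M\times(0,T))$ that satisfies \eqref{mcf} pointwise.
\end{den}

We denote by $z$ the vertical coordinate in $M\times\R$ and by $\Sigma_t$ the graph of $u(\cdot,t)$. For a function $\Phi$ on $M\times\R$, possibly depending on time, and a tangent hyperplane $\Pi$, we set
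\[
\mathcal H_\Pi\Phi:=\Phi_t-\tr_\Pi D^2\Phi\,.
\]
If $d/dt$ is the derivative along the normal motion of $\Sigma_t$, then
\begin{equation}\label{heat}
\Big(\frac{d}{dt}-\Delta_{\Sigma_t}\Big)\Phi=\mathcal H_{T\Sigma_t}\Phi\,.
\end{equation}
In $\R^N$, comparison with shrinking spheres gives the local bound
\begin{equation}\label{spheres}
\inf_{B_R(x)}u_0-R\le u(x,t)\le\sup_{B_R(x)}u_0+R\,,\qquad R=\sqrt{2Nt+1}\,.
\end{equation}

\begin{pro}\label{exist}
\emph{(i)} On a closed manifold, every smooth datum gives rise to exactly one solution. It is smooth on $M\times[0,+\infty)$, and any two such solutions satisfy $\|u(t)-v(t)\|_\infty\le\|u_0-v_0\|_\infty$.

\emph{(ii)} Let $\{D_n\}$ be an exhaustion of $M$ by open sets, and let $u_n\in C^\infty(D_n\times[0,+\infty))$ solve the equation in \eqref{mcf}. Suppose that, on each compact set, $u_n(\cdot,0)=u_0$ for large $n$, and that $\{u_n\}$ is locally uniformly bounded in $M\times[0,+\infty)$. Then a subsequence converges in $C^\infty_{\rm loc}(M\times[0,+\infty))$ to a solution of \eqref{mcf}.
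\end{pro}

\begin{proof}
The contraction estimate, hence uniqueness, follows from the maximum principle. By the local theory of quasilinear uniformly parabolic equations \cite[Chapters IV and VI]{LSU}, everything else reduces to gradient bounds. The function $\omega=\sqrt{1+|\nabla u|^2}$ satisfies
\[
\Big(\frac{d}{dt}-\Delta_{\Sigma_t}\Big)\omega=-\big(|A|^2+\mathrm{Ric}(\nu,\nu)\big)\,\omega-\frac{2|\nabla^{\Sigma_t}\omega|^2}{\omega}\le C\omega-\frac{2|\nabla^{\Sigma_t}\omega|^2}{\omega}
\]
over any compact set, where $\nu$ and $A$ are the unit normal and the second fundamental form of $\Sigma_t$. This proves (i).

For (ii) we use Korevaar's cut-off \cite{K}. Fix a compact set and a bounded time interval. Choose $\zeta\in C^\infty(M)$ such that, for large $n$, $\zeta+u_n\ge1$ on that set and $\zeta+u_n<0$ on the boundary of a precompact neighbourhood of it. Put $\varphi=e^{K(\zeta+z)}-1$. Since
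\[
|\nabla^{\Sigma_t}(\zeta+z)|^2\ge1-\omega^{-2}-2|\nabla\zeta|\,\omega^{-1},
\]
by \eqref{heat} there are $K$ and $\omega_0$, independent of $n$, such that $(d/dt-\Delta_{\Sigma_t})\varphi<0$ where $\omega\ge\omega_0$. At a positive maximum of $e^{-Ct}\varphi\,\omega$ with $t>0$ the gradient terms cancel, and we get $(d/dt-\Delta_{\Sigma_t})\varphi\ge0$. So the maximum is attained at $t=0$ or at a point where $\omega<\omega_0$.
\end{proof}

We now describe the setting of the construction. Let $S\subset M$ be an embedded hypersurface with a unit normal field $\mathsf n$, and let $\tau:S\to(0,1)$ be a smooth proper surjection without critical points. One should think of $\tau$ as the arrival time of the fronts. Set
\[
k:=\frac1{|\nabla\tau|}\,,\qquad L:=k\tau\,.
\]
Points of $S\times\R$ are written $\xi=(\sigma,z)$. Let $d$ be the distance associated with the metric $k^{-2}(g_S+dz^2)$, namely the travel time at speed $k$, and let $B(\xi,r)$ be its closed balls. The gradient of $\tau$ has length one in this metric. In particular $\tau$ is $1$-Lipschitz for $d$, and $B(\xi,r)$ is compact if $r<\tau(\xi)<1/2$.

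\begin{den}\label{channel}
The pair $(S,\tau)$ is a \emph{channel} if there are $C_0>0$ and $\tau_*\in(0,1/2)$ such that the following holds.
\begin{enumerate}
\item[(C1)] The Fermi map $(\sigma,y)\mapsto\exp_\sigma(y\,\mathsf n)$ is a diffeomorphism of $\{|y|<L(\sigma)\}$ onto an open subset of $M$, and the image points leave every compact set as $\tau(\sigma)\to0$.
\item[(C2)] $L\ge\tau^{1/4}$ where $\tau\le\tau_*$.
\item[(C3)] If $\tau(\sigma_0)\le\tau_*$, the points of $S$ within $d$-distance $\frac23\tau(\sigma_0)$ of $\sigma_0$ lie in a chart with the following property. After all lengths are divided by $L(\sigma_0)$, the metric of $M$ in Fermi coordinates, its inverse, and the function $\log(k/k(\sigma_0))$ have $C^3$ norms at most $C_0$ over those points.
\end{enumerate}
\end{den}

Two examples in $\R^2$, with $S$ contained in the axis $y=0$, are
\begin{align}
&S=\{x>0\},&&\tau=e^{-x},&&k=e^x,&&L=1\,;\label{ex1}\\
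&S=\{x>1\},&&\tau=x^{-\alpha},&&k=x^{1+\alpha}/\alpha,&&L=x/\alpha\qquad(0<\alpha<1)\,.\label{ex2}
\end{align}
By Proposition \ref{room}, every noncompact manifold contains a channel with $L\le1$.

Functions on $S$ are extended to be independent of $y$ and $z$. With $\mathsf h:=\Delta y|_S$, the \emph{phase} is
\[
\eta:=k(\sigma)\,\big(y+t\,\mathsf h(\sigma)\big)\,.
\]
The term $t\mathsf h$ accounts for the motion of $S$ by its own mean curvature, and it vanishes in \eqref{ex1}--\eqref{ex2}. Given a smooth solution $u$, we say that a set of phases $I\subset\R$ is \emph{covered over $E\subset S\times\R$ at time $t$} if
\[
z<u(\sigma,y,t)\qquad\text{whenever }(\sigma,z)\in E\text{ and }\eta(\sigma,y,t)\in I\,.
\]

In the next two statements $\xi_0$ is a point with $\tau_0:=\tau(\xi_0)\le\tau_*$, we put $\eps:=\tau_0^{1/4}$, and $0\le t'\le t''\le2\tau_0$. They hold, after decreasing $\tau_*$, with a constant $C_1$ that depends only on the channel. Both are local: $u$ need only be a smooth solution near the set where $|y|\le L/2$ and $\sigma$ lies in the projection of the balls involved.

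\begin{pro}[Erosion of a wall]\label{erosion}
Let $0<r\le\tau_0/2$, and let $[\eta_1,\eta_2]\subset[-\pi,2\pi]$ have length at least $3$. Suppose that $[\eta_1,\eta_2]$ is covered over $B(\xi_0,r)$ at time $t'$, and that
\[
t''-t'\le\frac{\eta_2-\eta_1}{\pi}\,r-C_1\eps\tau_0\,.
\]
Then $[\eta_1+3\eps,\eta_2-3\eps]$ is covered over $\xi_0$ at time $t''$.
\end{pro}

\begin{pro}[Closing of a trench]\label{closing}
Let $0\le\beta\le1/4$ and $J=[-\beta,\pi+\beta]$. Let $\xi:[t',t'']\to B(\xi_0,\tau_0/2)$ be a smooth curve with $d$-speed at most $1-\beta-C_1\eps$. Suppose that $J$ is covered over $B(\xi(t'),\eps\tau_0)$ at time $t'$, and that $\partial J$ is covered over $B(\xi(t),\eps\tau_0)$ at each time $t\in[t',t'']$. Then $J$ is covered over $\xi(t'')$ at time $t''$.
\end{pro}

\section{Proofs of the main results}\label{proofs}

Fix a channel. For small $t_0>0$ and $j\ge0$, put
\begin{gather*}
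t_j=(4/5)^j\,t_0\,,\qquad \mu_j=t_j^{19/16},\qquad \beta_j=200\,t_j^{1/4},\\
L_j=\max\{L:\ t_j/2\le\tau\le10t_j\}\,,\qquad\delta_j=t_j^{1/16}L_j\,,\qquad s_j=1+3\sum_{i=1}^j\delta_i\,.
\end{gather*}
At time $t_j$, the merging front will have a lead $\mu_j$ at all heights up to $s_j$. To control the erosion from the top, we need a smooth height $H:S\to(0,+\infty)$ and a function $\hat\tau$ on $S\times\R$ such that:
\begin{enumerate}
\item[(H1)] $0\le\hat\tau\le\tau$, and $\hat\tau$ is $1$-Lipschitz for $d$;
\item[(H2)] if $\hat\tau(\xi)>0$ and $\tau(\xi)\le\tau_*$, then $z<H$ on $B(\xi,\tau(\xi)/2)$;
\item[(H3)] for all small $t_0$ and all $j$, we have $\hat\tau=\tau$ where $z\le s_j$ and $t_j/2\le\tau\le10t_j$.
\end{enumerate}
By (C2) we may assume that $kL>4\pi$ where $\tau\le\tau_*$. Let $0\le\chi\le1$ be a smooth cut-off function, equal to $1$ near $0$ and supported in $[0,\tau_*)$. We define
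\begin{equation}\label{datum}
u_0:=\chi(\tau)\,H\,\vartheta\big(-2\tau^{-1/4}\sin(ky)\big)\quad\text{where }|ky|\le2\pi\,,\qquad u_0:=0\quad\text{elsewhere}.
\end{equation}
This is a smooth function on $M$, by (C1). Both nonuniqueness statements are consequences of the following result.

\begin{pro}\label{key}
Assume \emph{(H1)--(H3)}, and suppose that $H$ is bounded or that $M$ is Euclidean. For every small $t_0>0$ there is $o\in M$ such that, for each $c\in[-1,1]$, problem \eqref{mcf} with datum \eqref{datum} has a solution $u\in C^\infty(M\times[0,+\infty))$ with $|u|\le\sup H$ and $u(o,t_0)=c$.
\end{pro}

\begin{proof}
Throughout, $t_0$ is small independently of $j$ and $n$. In particular $\chi=1$ on $[0,20t_0]$.

For $n\ge1$ let $0\le\zeta_n\le1$ be a smooth function, compactly supported in $\{\tau<20t_n,\ |y|<L\}$ and equal to $1$ on $\{t_n/4\le\tau\le15t_n,\ |ky|\le2\pi\}$. Let $\{D_n\}$ be an exhaustion by precompact open sets, with $D_n\supset\{t_n/4\le\tau\le\tau_*,\ |y|\le L/2\}$. Embed a neighbourhood of $\overline{D_n}$ isometrically in a closed manifold of the same dimension, by doubling a larger smooth domain. For $\theta\in[-1,1]$, let $u_{n,\theta}$ be the solution on that closed manifold whose datum is
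\[
(1-\zeta_n)\,u_0+\theta\,\zeta_nH
\]
multiplied by a cut-off function equal to $1$ on $D_n$. Let $o$ be a point such that $\tau(o)=t_0-\mu_0$ and $\eta(o,t_0)=0$. We claim that
\begin{equation}\label{claim}
u_{n,1}(o,t_0)>1\qquad\text{for every }n\,.
\end{equation}

Assume \eqref{claim} for the moment. Reversing $\mathsf n$ changes the signs of $\eta$ and of \eqref{datum}, and the equation is odd in $u$. Hence also $u_{n,-1}(o,t_0)<-1$. By Proposition \ref{exist}(i), the value $u_{n,\theta}(o,t_0)$ is continuous in $\theta$, so it equals $c$ for some $\theta_n$. The supports of $\zeta_n$ leave every compact set. The functions $u_{n,\theta_n}$ are locally uniformly bounded, either by $\sup H$ or by \eqref{spheres}. Proposition \ref{exist}(ii) then yields the required solution.

To prove \eqref{claim}, let $u=u_{n,1}$. The phases of the two walls, and those of the merged wall, are
\[
W_\beta:=[-\pi+\beta,-\beta]\cup[\pi+\beta,2\pi-\beta]\,,\qquad I_\beta:=[-\pi+\beta,2\pi-\beta]\,.
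\]
We shall show, for $j=n,n-1,\dots,0$, that at time $t_j$:
\begin{enumerate}
\item[(A$_j$)] $W_{\beta_j}$ is covered over every point with $\tau\le10t_j$ such that either $\hat\tau\ge t_j+\mu_j/100$, or $z\le s_j$ and $\tau\ge t_j-\mu_j$;
\item[(B$_j$)] $I_{\beta_j}$ is covered over every point with $z\le s_j$ and $\mu_j/100\le t_j-\tau\le\mu_j$.
\end{enumerate}
Since $s_0=1$ and $0\in I_{\beta_0}$, statement (B$_0$) contains \eqref{claim}. Note that, by (H1) and (H3), all the points in (A$_j$) and (B$_j$) satisfy $\hat\tau>0$ and $t_j-\mu_j\le\tau\le10t_j$.

\smallskip
\noindent\emph{The case $j=n$.} Let $\xi$ be one of those points. By (H2) and the choice of $\zeta_n$, the interval $[-\pi,2\pi]$ is covered over $B(\xi,\tau(\xi)/2)$ at time $0$. As $t_n\le1.1\,\tau(\xi)$ and $3\tau(\xi)^{1/4}\le\beta_n$, Proposition \ref{erosion} shows that $I_{\beta_n}$ is covered over $\xi$ at time $t_n$.

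\smallskip
Now assume (A$_j$) and (B$_j$) for some $j\ge1$. We write $\mu,\delta,s$ for $\mu_j,\delta_j,s_j$, and we put $\beta'=205\,t_j^{1/4}$ and $\beta''=210\,t_j^{1/4}$. Then
\begin{equation}\label{numbers}
\beta''\le\beta_{j-1}\,,\qquad\tfrac54\mu\le\mu_{j-1}\le\tfrac43\mu\,,\qquad s_{j-1}=s-3\delta\,,\qquad t_j^{5/4}=t_j^{1/16}\mu\,.
\end{equation}
By the last identity, any error $O(t_j^{5/4})$ is negligible with respect to $\mu$. Steps 1--3 take place in the region $\{t_j/2\le\tau\le10t_j\}$, where $k\le2L_j/t_j$. There, along a path of $d$-length at most $\mu$, the coordinate $z$ changes by at most $2L_jt_j^{3/16}<\delta$.

\smallskip
\noindent\emph{Step 1: the walls persist.} Let $b(z)$ equal $\mu$ for $z\le s-\delta$, equal $-\mu/100$ for $z\ge s$, and be affine in between. We show that there is $C_2$, depending only on the channel, such that for $t\in[t_j,t_{j-1}]$
\begin{equation}\label{s1}
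\tau(\xi)\le4t_j\,,\quad(\hat\tau+b)(\xi)\ge t+C_2t_j^{5/4}\quad\Longrightarrow\quad W_{\beta'}\text{ is covered over }\xi\text{ at time }t.
\end{equation}

We have $k|b'|\le3t_j^{1/8}$. Where $b'\ne0$, (H3) gives $\hat\tau=\tau$, so the gradients of $\hat\tau$ and $b$ are orthogonal. Hence, in the region under consideration, the gradient of $\hat\tau+b$ has $d$-length at most $(1+9t_j^{1/4})^{1/2}$.

Put $r=t-t_j+C_3t_j^{5/4}$, with $C_3$ so large that
\[
t-t_j\le(1-2\beta_j/\pi)\,r-C_1(4t_j)^{5/4}.
\]
Since $\tau(\xi)\ge t-\mu$ and $t-t_j\le t/5$, we have $r\le\tau(\xi)/2$ and $t\le2\tau(\xi)$, and $B(\xi,r)$ lies in the region. If $C_2$ is large, then $\hat\tau+b\ge t_j$ on $B(\xi,r)$. So each point of this ball satisfies one of the two alternatives in (A$_j$). We obtain \eqref{s1} by applying Proposition \ref{erosion} to both intervals of $W_{\beta_j}$, since $3(4t_j)^{1/4}\le5t_j^{1/4}$.

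\smallskip
\noindent\emph{Step 2: the trench closes.} We show that, for $t\in[t_j,t_{j-1}]$ and $\xi=(\sigma,z)$,
\begin{equation}\label{s2}
z\le s-2\delta\,,\quad0.011\,\mu\le t-\tau(\xi)\le0.99\,\mu\quad\Longrightarrow\quad I_{\beta'}\text{ is covered over }\xi\text{ at time }t.
\end{equation}

Consider the curve, defined on $[t_j,t]$ and ending at $\xi$, which moves at constant height in the direction of $\nabla\tau$ with $d$-speed $1-\beta'-C_1\tau(\xi)^{1/4}$. Along it, the difference between the current time and $\tau$ changes by $O(t_j^{5/4})$. Therefore, on the ball of radius $\tau(\xi)^{5/4}$ around the moving point, this difference stays between $0.01\,\mu$ and $0.995\,\mu$. On that ball the height is at most $s-\delta$, so that $\hat\tau+b=\tau+\mu$.

By \eqref{s1}, $W_{\beta'}$ is covered over the moving ball at all times, and it contains the endpoints of $J=[-\beta',\pi+\beta']$. By (B$_j$), $J$ is covered over the initial ball at time $t_j$. Since $I_{\beta'}=J\cup W_{\beta'}$, Proposition \ref{closing} gives \eqref{s2}.

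\smallskip
\noindent\emph{Step 3: the lead grows.} We show that
\begin{equation}\label{s3}
z\le s-3\delta\,,\quad0.5\,\mu\le t_{j-1}-\tau(\xi)\le1.8\,\mu\quad\Longrightarrow\quad I_{\beta''}\text{ is covered over }\xi\text{ at time }t_{j-1}.
\end{equation}

Let $t'=\tau(\xi)+0.5\,\mu\in[t_j,t_{j-1}]$. By \eqref{s2}, $I_{\beta'}$ is covered over $B(\xi,0.48\,\mu)$ at time $t'$. This interval has length $3\pi-2\beta'$, and
\[
\frac{3\pi-2\beta'}{\pi}\cdot0.48\,\mu-C_1\tau(\xi)^{5/4}\ge1.4\,\mu\ge t_{j-1}-t'.
\]
Thus \eqref{s3} follows from Proposition \ref{erosion}.

\smallskip
\noindent\emph{Step 4: conclusion.} Statement (B$_{j-1}$) follows from \eqref{numbers}, \eqref{s2} and \eqref{s3}. Let $\xi$ be a point as in (A$_{j-1}$), and suppose first that $\tau(\xi)\le4t_j$. If $\hat\tau\ge t_{j-1}+\mu_{j-1}/100$, then $\hat\tau+b\ge t_{j-1}+\mu/400$, and \eqref{s1} applies. If instead $z\le s_{j-1}$ and $\tau\ge t_{j-1}-\mu_{j-1}$, we use \eqref{s1} when $\tau\ge t_{j-1}-\mu/2$, and \eqref{s3} otherwise.

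Suppose finally that $4t_j<\tau(\xi)\le10t_{j-1}$, and let $\eps=\tau(\xi)^{1/4}$. We have $u(\cdot,0)\ge u_0$ in $D_n$. By (H2) and \eqref{datum}, $W_{2\eps}$ is therefore covered over $B(\xi,\tau(\xi)/2)$ at time $0$. Since $t_{j-1}\le\frac5{16}\tau(\xi)$ and $5\eps\le\beta_{j-1}$, Proposition \ref{erosion} shows that $W_{\beta_{j-1}}$ is covered over $\xi$ at time $t_{j-1}$. This proves (A$_{j-1}$).
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
The implication (b)$\Rightarrow$(c) is clear, and (c)$\Rightarrow$(a) follows from Proposition \ref{exist}(i).

Assume (a), and take a channel with $L\le1$, as provided by Proposition \ref{room}. Let
\[
H=5\,,\qquad\hat\tau=\tau\cos f\,,\qquad f=\min\{(z-2)_+,\pi/2\}\,.
\]
Then $k^2|\nabla\hat\tau|^2\le\cos^2f+L^2\sin^2f\le1$, which gives (H1). If $\hat\tau(\xi)>0$, the height of $\xi$ is less than $2+\pi/2$. On $B(\xi,\tau(\xi)/2)$ we have $k\le2/\tau(\xi)$, so the height there is less than $3+\pi/2<5$. This is (H2). Finally $s_j\le1+3\sum_{i\ge1}t_i^{1/16}\le2$ for small $t_0$, whence (H3). Now (b) follows from Proposition \ref{key}, with $t_0<T$.
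\end{proof}

\begin{proof}[Proof of Theorem \ref{sharp}, (b')$\Rightarrow$(a')]
Let $m>2$. It is enough to find a counterexample in $\R^2$, since solutions can be extended to be independent of the remaining variables. Take the channel \eqref{ex2} with $2+5\alpha/4\le m$. Set $\hat\tau=\tau\cos f$, where
\[
f=0\quad\text{for }z\le x\,,\qquad f=\min\Big\{\frac\alpha2\log\frac zx\,,\frac\pi2\Big\}\quad\text{for }z>x\,.
\]
Where $0<f<\pi/2$ we have
\[
k^2|\nabla\hat\tau|^2=\Big(\cos f-\frac{\sin f}2\Big)^2+\Big(\frac{x\sin f}{2z}\Big)^2\le1\,,
\]
so (H1) holds. Moreover, $\hat\tau>0$ implies $z<e^{\pi/\alpha}x$. On $B(\xi,\tau(\xi)/2)$ the abscissa changes by a bounded factor, and the height changes by $O(x)$. Hence (H2) holds with $H=C_\alpha x$ for a large constant $C_\alpha$. Since $L_i=\alpha^{-1}(t_i/2)^{-1/\alpha}$ grows geometrically, for small $t_0$ we have
\[
s_j\le1+C\,t_0^{1/16}\,t_j^{-1/\alpha}\le(10t_j)^{-1/\alpha},
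\]
and the last quantity is at most $x$ where $\tau\le10t_j$. This gives (H3).

By Proposition \ref{key}, the datum \eqref{datum} has infinitely many solutions that differ before time $T$. On its support,
\[
|\nabla u_0|\le CHk\,\tau^{-1/4}\le Cx^{2+5\alpha/4},
\]
so \eqref{growth} holds.
\end{proof}

\begin{proof}[Proof of Theorem \ref{sharp}, (a')$\Rightarrow$(b')]
In this proof $x$ and $y$ are points of $\R^N$, and $\langle y\rangle=(1+|y|^2)^{1/2}$. By \cite[Theorem 5.1]{EH} a global solution exists. It obeys the interior estimate of \cite[Theorem 2.1]{EH}, which yields
\[
\sqrt{1+|\nabla u(x,t)|^2}\le R^2\sup_{B_R(x)}\sqrt{1+|\nabla u_0|^2}\,,\qquad R^2=2Nt+1\,.
\]
So this particular solution satisfies $|\nabla u|\le K\langle x\rangle^2$, with $K$ uniform on bounded time intervals. By iteration, it suffices to prove the following: if $u$ and $v$ are any two solutions with the same datum, and $|\nabla u_0|\le K\langle x\rangle^2$, then $u\le v$ for $t\le1/\Lambda$, where $\Lambda=\Lambda(N,K)\ge1$.

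By \eqref{spheres} there is $K_1=K_1(N,K)\ge1$ such that, for $|x-y|\le1$ and $t\le1$,
\begin{equation}\label{apriori}
u(x,t)-v(y,t)\le K_1\langle y\rangle^2,\qquad u_0(x)-u_0(y)\le K_1\langle y\rangle^2|x-y|\,.
\end{equation}
Let $\Gamma(w)=-\log\cos|w|$, which is smooth for $w\in\R^N$ with $|w|<\pi/2$. For $\eps>0$ define
\[
h=4K_1\eps\,e^{\Lambda t}\langle y\rangle^4,\qquad\rho=\eps\,e^{-\Lambda t}\langle y\rangle^2,\qquad\Psi(x,y,t)=h+\rho\,\Gamma\Big(\frac{x-y}\rho\Big).
\]
We claim that $u(x,t)-v(y,t)<\Psi$ whenever $|x-y|\le1$, $|x-y|<\pi\rho/2$ and $t\le1/\Lambda$. The conclusion then follows by taking $x=y$ and letting $\eps\to0$.

Since $h\ge4K_1\rho\langle y\rangle^2$, \eqref{apriori} proves the claim at $t=0$ and wherever $\rho\ge1/2$. The set $\{\rho\le1/2\}$ is bounded, and $\Psi\to+\infty$ as $|x-y|\to\pi\rho/2$. Hence, if the claim fails, there is a first contact point with $t>0$ and $|x-y|<\pi\rho/2<1$. At that point put
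\[
w=\frac{x-y}\rho\,,\qquad p=\nabla\Gamma(w)\,,\qquad P=\sqrt{1+|p|^2}=\frac1{\cos|w|}\,,\qquad\Xi=w\cdot p-\Gamma(w)\,.
\]
Elementary computations give $\Gamma=\log P$, $0\le\Xi\le CP$, $P\le C(1+\Xi)$ and
\begin{equation}\label{gamma}
D^2\Gamma(V,V)\le(p\cdot V)^2+P|V|^2\qquad\forall V\in\R^N.
\end{equation}
From here on $C$ depends only on $N$ and $K_1$. The first order conditions at the contact point read
\[
\nabla u(x)=p\,,\qquad\nabla v(y)=q:=p-\nabla h+\Xi\,\nabla\rho\,.
\]
The upward unit normals of the two graphs differ by at most $2|p-q|/P$. Rotating one normal onto the other, we find orthonormal bases $E_i=(X_i,p\cdot X_i)$ and $E_i'=(Y_i,q\cdot Y_i)$ of the two tangent spaces such that
\begin{equation}\label{bases}
|E_i-E_i'|\le\frac{2|p-q|}{P}\le C\Big(\frac{|\nabla h|}P+\rho\Big).
\end{equation}
The equation says that $u_t=\sum_iD^2u(X_i,X_i)$ and $v_t=\sum_iD^2v(Y_i,Y_i)$. Set $V_i=X_i-Y_i-(\nabla\rho\cdot Y_i)\,w$. The second order conditions in the directions $(X_i,Y_i)$ give
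\begin{equation}\label{second}
\Lambda(h+\rho\,\Xi)=\Psi_t\le u_t-v_t\le\sum_i\Big[D^2h(Y_i,Y_i)-\Xi\,D^2\rho(Y_i,Y_i)+\frac1\rho D^2\Gamma(V_i,V_i)\Big].
\end{equation}
In $p\cdot V_i$ the terms containing $\Xi$ cancel:
\[
p\cdot V_i=(p\cdot X_i-q\cdot Y_i)-\nabla h\cdot Y_i-\Gamma\,\nabla\rho\cdot Y_i\,.
\]
By \eqref{bases}, it follows that $|p\cdot V_i|\le C\big(|\nabla h|+\rho(1+\log P)\big)$ and $|V_i|\le C(|\nabla h|/P+\rho)$. Then \eqref{gamma} yields
\[
D^2\Gamma(V_i,V_i)\le C\big(|\nabla h|^2+P\rho^2\big).
\]
Finally, $|\nabla h|^2/\rho\le64K_1e^{2\Lambda t}h\le Ch$ and $\rho\le h$. So \eqref{second} implies
\[
\Lambda(h+\rho\,\Xi)\le C(h+P\rho)\le C(h+\rho\,\Xi)\,,
\]
which is false if $\Lambda$ is large.
\end{proof}

\appendix

\section{Comparison principles for walls and trenches}\label{barriers}

Propositions \ref{erosion} and \ref{closing} rest on the following form of the avoidance principle.

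\begin{pro}\label{avoid}
Let $Q$ be a compact subset of $M\times\R\times[t',t'']$, and let $Q^\circ$ be its relative interior. Let $u$ be a smooth solution near the projection of $Q$, and let $\Phi\in C(Q)$ be smooth near its zeros in $Q^\circ$. Suppose that:
\begin{enumerate}[(i)]
\item $z<u$ at every point of $\{\Phi\le0\}$ that has $t=t'$ or lies outside $Q^\circ$;
\item at every zero of $\Phi$ in $Q^\circ$, we have $\mathcal H_\Pi\Phi>0$ for all hyperplanes $\Pi$ orthogonal to $\nabla\Phi$.
\end{enumerate}
Then $z<u$ on the whole of $\{\Phi\le0\}$.
\end{pro}

\begin{proof}
Otherwise there is a first time $t_*$ at which $\{\Phi\le0\}$ contains a point $X_*$ with $z\ge u$. By (i), $t_*>t'$ and $(X_*,t_*)\in Q^\circ$. By continuity, $\Phi\ge0$ on $\{z\ge u,\ t\le t_*\}$ near $(X_*,t_*)$. Add a nonnegative constant to $u$ so that its graph passes through $X_*$ at time $t_*$. On the resulting graphs, for $t\le t_*$, the function $\Phi$ has a local minimum equal to zero at $(X_*,t_*)$. Thus the tangent space $\Pi$ is orthogonal to $\nabla\Phi$, and $\mathcal H_\Pi\Phi\le0$ by \eqref{heat}. This contradicts (ii).
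\end{proof}

Fix $\xi_0=(\sigma_0,z_0)$. We divide lengths by $L(\sigma_0)$ and times by $L(\sigma_0)^2$, which preserves both the equation and the phase. Put
\[
\lambda=L(\sigma_0)^2/\tau_0\,,\qquad\kappa=k/k(\sigma_0)\,,\qquad\hat d=d/\tau_0\,.
\]
By (C2) we have $\lambda\ge\eps^{-2}$. In the new units $\tau_0$ becomes $1/\lambda$, the distance $\hat d$ is that of the metric $\kappa^{-2}(g_S+dz^2)$, and $\eta=\lambda\kappa(y+t\mathsf h)$. We work where $|\eta|\le2\pi$ and $0\le t\le2/\lambda$, so that $y=O(1/\lambda)$. All the constants below depend only on $N$ and $C_0$. A superscript $\Pi$ denotes orthogonal projection onto $\Pi$.

By (C3),
\[
e:=\frac{\nabla\eta}{\lambda\kappa}=\nabla y+O(1/\lambda)\,,\qquad D^2\eta=\lambda\kappa\,D^2y+\lambda\,(d\kappa\otimes dy+dy\otimes d\kappa)+O(1)\,.
\]
Since $D^2y(\nabla y,\cdot)=0$, we have $\tr_\Pi D^2y=\mathsf h+O(1/\lambda)+O(|(\nabla y)^\Pi|)$. As $\eta_t=\lambda\kappa\mathsf h$, it follows that
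\begin{equation}\label{Heta}
|\mathcal H_\Pi\eta|\le C\,(1+\lambda|e^\Pi|)\qquad\text{for every hyperplane }\Pi\,.
\end{equation}

Both barriers have the form
\[
\Phi=\psi(\xi,t)\pm\frac{G(\eta)}{\lambda\kappa^2}\,,\qquad\text{with}\quad|\nabla\psi|\le C,\quad|D^2\psi|\le\frac C\eps,\quad0\le G\le C\lambda,\quad|G'|\le\frac{C\lambda}\eps
\]
at the zeros of $\Phi$. Write $\kappa\nabla\Phi=q\pm G'e$, where $q=\kappa\nabla\psi\pm\lambda^{-1}\kappa\,G\,\nabla\kappa^{-2}$ is bounded and orthogonal to $\nabla y$. If $\Pi$ is orthogonal to $\nabla\Phi$, then $q^\Pi=\mp G'e^\Pi$, and in particular $|G'||e^\Pi|\le C$. Expanding, we find
\[
\mathcal H_\Pi\Phi=\mathcal H_\Pi\psi\mp\lambda G''|e^\Pi|^2\pm\frac1\lambda\Big[\frac{G'}{\kappa^2}\,\mathcal H_\Pi\eta+G\,\mathcal H_\Pi\kappa^{-2}-2\lambda\kappa\,G'\,e^\Pi\cdot\nabla\kappa^{-2}\Big].
\]
By \eqref{Heta} the last term is $O(1/\eps)$. Since $1/\eps\le\eps\lambda$, we obtain
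\begin{equation}\label{HPhi}
\mathcal H_\Pi\Phi=\psi_t\mp\lambda G''|e^\Pi|^2+O(\eps\lambda)\,.
\end{equation}
Moreover,
\begin{equation}\label{gram}
\min\{1,|q|^2\}-\frac C\lambda\le(1+G'^2)|e^\Pi|^2=|e^\Pi|^2+|q^\Pi|^2\le\max\{1,|q|^2\}+\frac C\lambda\,.
\end{equation}
Indeed, the Gram matrix of $(e,q)$ is $\operatorname{diag}(1,|q|^2)+O(1/\lambda)$, and its largest eigenvalue bounds $(e\cdot X)^2+(q\cdot X)^2$ for every unit vector $X$. For the upper bound, take $X\in\Pi$ parallel to both $e^\Pi$ and $q^\Pi$. For the lower bound, take $X$ normal to $\Pi$ and subtract from $|e|^2+|q|^2$.

\begin{proof}[Proof of Proposition \ref{erosion}]
Let $\gamma=\pi/(\eta_2-\eta_1-4\eps)\in[1/3,2]$, let $K=e^{2C_0}\ge\kappa^2$, and define $G_1$ by $e^{\gamma G_1}=K\lambda/\eps$. Then $G_1\le C\log\lambda\le C\eps\lambda$. Fix a smooth function $0\le\chi_0\le1$, equal to $1$ on $(-\infty,0]$ and to $0$ on $[1,+\infty)$. Let $G$ solve
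\[
G''=\gamma\,(1+G'^2)\,\chi_0(G-G_1)\,,\qquad G(\bar\eta)=G'(\bar\eta)=0\,,\qquad\bar\eta=(\eta_1+\eta_2)/2\,.
\]
The first integral
\[
\sqrt{1+G'^2}=\exp\Big(\gamma\int_0^G\chi_0(s-G_1)\,ds\Big)
\]
shows that $|G'|\le C\lambda/\eps$ everywhere, and that $|G'|\ge K\lambda/(2\eps)$ where $G\ge G_1$. As long as $G\le G_1$, we have $G=-\gamma^{-1}\log\cos\gamma(\eta-\bar\eta)$. So $G$ reaches the level $G_1$ at a distance between $2\eps$ and $3\eps$ from each endpoint. It follows that
\[
G\le G_1\ \text{ on }[\eta_1+3\eps,\eta_2-3\eps]\,,\qquad K\lambda\le G(\eta_1)=G(\eta_2)\le C\lambda\,.
\]

Mollifying $\hat d(\cdot,\xi_0)$ at scale $\eps$ in the chart of (C3), we get a smooth function $\psi_0$ with
\[
|\psi_0-\hat d(\cdot,\xi_0)|\le C\eps\,,\qquad\kappa|\nabla\psi_0|\le1+C\eps\,,\qquad|D^2\psi_0|\le C/\eps\,.
\]
Let $\hat r=r/\tau_0\le1/2$, and let $C'$ be a large constant. On $Q=\{\hat d(\xi,\xi_0)\le\hat r,\ \eta_1\le\eta\le\eta_2,\ t'\le t\le t''\}$ consider
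\[
\Phi=\psi_0-\hat r+C'\eps+(\gamma+C'\eps)\,\lambda\,(t-t')+\frac{G(\eta)}{\lambda\kappa^2}\,.
\]
We have $\Phi>0$ where $\hat d=\hat r$ and where $\eta\in\{\eta_1,\eta_2\}$. Hence hypothesis (i) of Proposition \ref{avoid} holds. Where $G''\ne0$ we have $G\le G_1+1$, and thus $|q|\le1+C\eps$. By \eqref{HPhi} and \eqref{gram},
\[
\mathcal H_\Pi\Phi\ge(\gamma+C'\eps)\lambda-\gamma\lambda-C\eps\lambda>0
\]
if $C'$ is large, which is hypothesis (ii). Finally, for $\xi=\xi_0$, $t=t''$ and $\eta\in[\eta_1+3\eps,\eta_2-3\eps]$,
\[
\Phi\le\frac{\pi}{\eta_2-\eta_1}\,\lambda(t''-t')-\hat r+C\eps\le0\,,
\]
provided $C_1$ is large.
\end{proof}

\begin{proof}[Proof of Proposition \ref{closing}]
Let $\gamma=1-\beta-\eps$, so that $\gamma(\pi/2+\beta)\le\pi/2-\eps$. Put $G=-\gamma^{-1}\log\cos\gamma(\eta-\pi/2)$. On $J$ we have
\[
G''=\gamma(1+G'^2)\,,\qquad0\le G\le C\log(1/\eps)\,,\qquad|G'|\le C/\eps\,.
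\]
On $Q=\{\hat d(\xi,\xi(t))\le\eps,\ \eta\in J,\ t'\le t\le t''\}$ consider
\[
\Phi=\hat d(\xi,\xi(t))-\frac\eps2-\frac{G(\eta)}{\lambda\kappa^2}\,.
\]
The set $\{\Phi\le0\}$ is a small neck joining the two sides of the trench. Since $\lambda\ge\eps^{-2}$, we have $G/(\lambda\kappa^2)<\eps/4$ if $\tau_*$ is small. So $\Phi>0$ where $\hat d=\eps$, and hypothesis (i) of Proposition \ref{avoid} follows from our assumptions.

At the zeros of $\Phi$ we have $\eps/2\le\hat d\le\eps$. By (C3), the distance is smooth there, with Hessian $O(1/\eps)$, and $|q|=1+O(\eps)$. Its time derivative is at least $-(1-\beta-C_1\eps)\lambda$. By \eqref{HPhi} and \eqref{gram},
\[
\mathcal H_\Pi\Phi\ge-(1-\beta-C_1\eps)\lambda+\gamma\lambda-C\eps\lambda>0
\]
if $C_1$ is large. The conclusion follows, because $\Phi<0$ where $\xi=\xi(t)$.
\end{proof}

\section{Channels in noncompact manifolds}\label{channels}

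\begin{pro}\label{room}
Every connected, noncompact Riemannian manifold without boundary, of dimension $N\ge2$, contains a channel with $L\le1$.
\end{pro}

\begin{proof}
Take a minimizing ray for an auxiliary complete metric. A thin closed tubular neighbourhood of it gives a proper embedding of $[0,+\infty)\times\{w\in\R^{N-1}:|w|\le1\}$ in $M$. Let $\overline S$ be the image of $\{|w|=1/2\}$, let $r:\overline S\to[0,+\infty)$ be the first coordinate, and let $S=\overline S\cap\{r>0\}$. (For $N=2$ this set has two components, which is harmless.) The function $r$ is proper and has no critical points. Given a smooth function $\ell:[0,+\infty)\to(0,1]$, put
\[
\tau=\exp\Big(-\int_0^r\frac{ds}{\ell(s)}\Big),\qquad\text{so that}\qquad L=\frac{\ell(r)}{|\nabla r|}\,.
\]
By a partition of unity, $\ell+|\ell'|+|\ell''|+|\ell'''|$ can be made smaller than any prescribed positive continuous function of $r$. Since the slabs $\{R\le r\le R+1\}$ are compact, each of the requirements below is met by a smallness condition of this kind.

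First, we can ensure that $L\le1$. By the tubular neighbourhood theorem, we can also ensure that the Fermi map is an embedding on $\{|y|<L\}$ and moves points by at most $1$ in the auxiliary metric. This gives (C1).

Next, we require that $|\ell'|\le1/8$, and that $|\nabla r|\le\tau^{-1/16}$ for $r\ge1$. The former condition gives $(\log\ell)'\ge\frac18(\log\tau)'$, hence $\ell\ge\ell(0)\,\tau^{1/8}$. Therefore $L\ge\ell(0)\,\tau^{3/16}$ for $r\ge1$, and (C2) holds for small $\tau_*$.

Finally, let $r(\sigma_0)\ge1$. Divide lengths by $L(\sigma_0)$, and use normal coordinates of $S$ centred at $\sigma_0$. If $\ell$ and its first three derivatives are small enough, the following holds over the ball of radius $10$: the metric in Fermi coordinates is $C^3$-close to the Euclidean one, $L/L(\sigma_0)$ is $C^3$-close to $1$, and $\log(\tau/\tau(\sigma_0))$ is $C^3$-close to a linear function with unit gradient. Consider a path issuing from $\sigma_0$, of $d$-length at most $\frac23\tau(\sigma_0)$. As long as it stays in that ball, we have $k=L/\tau\le6k(\sigma_0)$ along it. So its rescaled length is at most $4$, and it never leaves the ball. This proves (C3).
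\end{proof}

\begin{thebibliography}{99}

\bibitem{BBBL} G.~Barles, S.~Biton, M.~Bourgoing, O.~Ley, \emph{Uniqueness results for quasilinear parabolic equations through viscosity solutions' methods}, Calc. Var. Partial Differential Equations 18 (2003), 159--179.

\bibitem{BBL1} G.~Barles, S.~Biton, O.~Ley, \emph{A geometrical approach to the study of unbounded solutions of quasilinear parabolic equations}, Arch. Ration. Mech. Anal. 162 (2002), 287--325.

\bibitem{BBL2} G.~Barles, S.~Biton, O.~Ley, \emph{Uniqueness for parabolic equations without growth condition and applications to the mean curvature flow in $\R^2$}, J. Differential Equations 187 (2003), 456--472.

\bibitem{BHSW} D.~Bianchi, B.~Hua, A.G.~Setti, R.K.~Wojciechowski, \emph{Nonlinear parabolic characterizations of stochastic completeness at infinity on weighted graphs}, arXiv:2608.11931.

\bibitem{BCaL} S.~Biton, P.~Cardaliaguet, O.~Ley, \emph{Nonfattening condition for the generalized evolution by mean curvature and applications}, Interfaces Free Bound. 10 (2008), 1--14.

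\bibitem{BChL} S.~Biton, E.~Chasseigne, O.~Ley, \emph{Uniqueness without growth conditions for the mean curvature equation with radial initial data}, Comm. Partial Differential Equations 28 (2003), 1503--1526.

\bibitem{BLT} T.~Bourni, M.~Langford, G.~Tinaglia, \emph{Collapsing ancient solutions of mean curvature flow}, J. Differential Geom. 119 (2021), 187--219.

\bibitem{CH} R.~Chen, B.~Hua, \emph{Nonlocal characterizations of stochastic completeness on complete Riemannian manifolds}, arXiv:2604.20205.

\bibitem{CK} K.-S.~Chou, Y.-C.~Kwong, \emph{On quasilinear parabolic equations which admit global solutions for initial data with unrestricted growth}, Calc. Var. Partial Differential Equations 12 (2001), 281--315.

\bibitem{CM} T.H.~Colding, W.P.~Minicozzi II, \emph{Sharp estimates for mean curvature flow of graphs}, J. Reine Angew. Math. 574 (2004), 187--195.

\bibitem{DS} P.~Daskalopoulos, M.~S\'aez, \emph{Uniqueness of entire graphs evolving by mean curvature flow}, J. Reine Angew. Math. 796 (2023), 201--227.

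\bibitem{EH} K.~Ecker, G.~Huisken, \emph{Interior estimates for hypersurfaces moving by mean curvature}, Invent. Math. 105 (1991), 547--569.

\bibitem{Gr} A.~Grigor'yan, \emph{Heat Kernel and Analysis on Manifolds}, AMS/IP Stud. Adv. Math. 47, 2009.

\bibitem{GIM} G.~Grillo, K.~Ishige, M.~Muratori, \emph{Nonlinear characterizations of stochastic completeness}, J. Math. Pures Appl. 139 (2020), 63--82.

\bibitem{GIMP} G.~Grillo, K.~Ishige, M.~Muratori, F.~Punzo, \emph{A general nonlinear characterization of stochastic incompleteness}, arXiv:2301.07942.

\bibitem{GMP} G.~Grillo, M.~Muratori, F.~Punzo, \emph{Fast diffusion on noncompact manifolds: well-posedness theory and connections with semilinear elliptic equations}, Trans. Amer. Math. Soc. 374 (2021), 6367--6396.

\bibitem{HP} M.A.~Herrero, M.~Pierre, \emph{The Cauchy problem for $u_t=\Delta u^m$ when $0<m<1$}, Trans. Amer. Math. Soc. 291 (1985), 145--158.

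\bibitem{I} T.~Ilmanen, \emph{Generalized flow of sets by mean curvature on a manifold}, Indiana Univ. Math. J. 41 (1992), 671--705.

\bibitem{K} N.~Korevaar, \emph{An easy proof of the interior gradient bound for solutions to the prescribed mean curvature equation}, Proc. Sympos. Pure Math. 45, Part 2 (1986), 81--89.

\bibitem{LSU} O.A.~Lady\v{z}enskaja, V.A.~Solonnikov, N.N.~Ural'ceva, \emph{Linear and Quasilinear Equations of Parabolic Type}, Transl. Math. Monogr. 23, Amer. Math. Soc., 1968.

\bibitem{P} L.T.~Peachey, \emph{Non-uniqueness of curve shortening flow}, arXiv preprint, 2022.

\end{thebibliography}

\end{document}
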